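\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cla}[theo]{Claim}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{prob}[theo]{Problem}
\newtheorem{defi}[theo]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{The minimum degree threshold for tight Hamilton cycles:\\ thin cuts and connected matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A basic problem on Dirac-type conditions asks which minimum $d$-degree forces a tight Hamilton cycle in a $k$-uniform hypergraph. The asymptotic answer was known for $k-d\le 3$. We determine it for all $1\le d<k$. The threshold is $1-b_{k-d}$, where $b_\ell$ is the least possible value of the largest point probability of a binomial distribution with $\ell$ trials. Thus a construction of Han and Zhao is asymptotically optimal in every case. The main tool is an isoperimetric theorem for pairs of cuts in a product space. It also solves asymptotically the connected version of the Erd\H{o}s matching problem at $n=(k+1)s$, for every $k$.
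\end{abstract}

\section{Introduction}

\noindent Let $H$ be a \emph{$k$-graph}, that is, a family of $k$-subsets (\emph{edges}) of a vertex set $V(H)$. We write $e(H)$ for its number of edges and $\nu(H)$ for the largest number of pairwise disjoint edges. For $1\le d<k$, the \emph{minimum $d$-degree} $\delta_d(H)$ is the largest $m$ such that every $d$-set of vertices lies in at least $m$ edges. A \emph{closed tight walk} is a cyclic sequence of vertices in which any $k$ consecutive terms form an edge, and its \emph{length} is the number of terms. It is a \emph{tight Hamilton cycle} if every vertex appears exactly once. A set of edges is \emph{tightly connected} if one can pass between any two of them within the set by exchanging one vertex at a time. The maximal such sets are the \emph{tight components} of $H$.

For a set $X$ of vertices and an integer $a$, let $H(X,a)$ be the $k$-graph on $n$ vertices with edge set
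\[
\{e : |e|=k,\ |e\cap X|\ne a\}.
\]
No tight component of $H(X,a)$ has edges on both sides of the missing layer. The density of that layer is governed by the number
\[
b_\ell:=\min_{0\le t\le 1}\ \max_i\ \PP[\Bin(\ell,t)=i].
\]
A short calculation (Lemma~\ref{bvalue}) gives
\begin{equation}\label{bformula}
b_\ell=\binom{\ell}{\lfloor \ell/2\rfloor}\frac{\lceil \ell/2\rceil^{\lceil \ell/2\rceil}(\lfloor \ell/2\rfloor+1)^{\lfloor \ell/2\rfloor}}{(\ell+1)^{\ell}}=(1+o(1))\sqrt{\frac{2}{\pi\ell}}.
\end{equation}

The Erd\H{o}s Matching Conjecture \cite{E65} predicts the largest size of an $n$-vertex $k$-graph with $\nu(H)\le s$. One of its main uses, developed by Alon et al.\ \cite{AFHRRS}, is to find the minimum degree that forces a perfect matching. Frankl, Lu, Ma and Wu \cite{FLMW} proved the conjecture for $k=4$ and large $n\ge 5s$, and deduced exact degree thresholds for matchings when $(k,d)\in\{(5,1),(6,2)\}$. Both questions have since advanced quickly. The conjecture now holds for all but finitely many triples $(n,k,s)$ \cite{CSW,IKK,Ling}, and we do not address the remaining ones. The proofs of Feige's inequality \cite{FHW,NW} settled the asymptotic threshold for perfect matchings for all $k$ and $d$; see \cite{MS} for an exposition.

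Dirac's theorem \cite{D52}, which these results generalize, gives more than a perfect matching: it gives a Hamilton cycle. Let $h_d(k)$ be the infimum of all $\delta$ such that, for large $n$, every $n$-vertex $k$-graph $H$ with $\delta_d(H)\ge\delta\binom{n-d}{k-d}$ has a tight Hamilton cycle. The following problem goes back to Katona and Kierstead \cite{KK99} for $d=k-1$, and is a main theme of the survey of R\"odl and Ruci\'nski \cite{RR10}.

\begin{prob}\label{problem}
Determine $h_d(k)$ for all $1\le d<k$.
\end{prob}

R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS08} proved that $h_{k-1}(k)=1/2$. R\"odl and Ruci\'nski \cite{RR10} conjectured that $h_d(k)$ always equals the threshold for perfect matchings. Han and Zhao \cite{HZ16} disproved this by using $H(X,a)$ to show that $h_d(k)\ge 1-b_{k-d}$. Reiher, R\"odl, Ruci\'nski, Schacht and Szemer\'edi \cite{RRRSS} proved $h_1(3)=5/9$. This was extended to $k-d=2$ by Polcyn, Reiher, R\"odl and Sch\"ulke \cite{PRRS} and by Lang and Sanhueza-Matamala \cite{LS22}. The latter paper also gives the general bound $h_d(k)\le 1-1/(2(k-d))$. Lang, Schacht and Volec \cite{LSV} obtained the value $5/8$ for $k-d=3$. To our knowledge, no value with $k-d\ge4$ was known. Table~\ref{table} collects these results.

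Our main theorem solves Problem~\ref{problem}.

\begin{theo}\label{main}
For all integers $1\le d<k$, we have $h_d(k)=1-b_{k-d}$.
\end{theo}

\noindent For example, $h_1(5)=409/625$ and $h_1(6)=11/16$.

\begin{table}[htbp]
\centering
\caption{Results on $h_d(k)$. The row marked $\bigstar$ is proved here.}\label{table}
\begin{tabular}{@{}llll@{}}
\toprule
 & \textbf{Parameters} & \textbf{Result} & \textbf{Ref.}\\
\midrule
\textbf{Bounds} & $1\le d<k$ & $h_d(k)\ge 1-b_{k-d}$ & \cite{HZ16}\\
 & $1\le d<k$ & $h_d(k)\le 1-1/(2(k-d))$ & \cite{LS22}\\
\midrule
\textbf{Values} & $k-d=1$ & $1/2$ & \cite{RRS08}\\
 & $k-d=2$ & $5/9$ & \cite{RRRSS,PRRS,LS22}\\
 & $k-d=3$ & $5/8$ & \cite{LSV}\\
 & $1\le d<k$ & $1-b_{k-d}$ & $\bigstar$\\
\bottomrule
\end{tabular}
\end{table}

Lang and Sanhueza-Matamala \cite{LS22,LS24} reduced Problem~\ref{problem} to finding a suitable tight component. Our contribution is to find that component. A \emph{fractional matching} gives the edges nonnegative weights with total at most $1$ at each vertex. It is \emph{perfect} if every such total equals $1$.

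\begin{theo}\label{structure}
Let $1\le d<k$ and $\eps>0$, and let $n$ be sufficiently large. Every $n$-vertex $k$-graph $H$ with $\delta_d(H)\ge(1-b_{k-d}+\eps)\binom{n-d}{k-d}$ has a tight component $T$ such that
\begin{enumerate}[(1)]
\item $e(T)\ge \frac12e(H)+\frac{\eps}{10}\binom nk$;
\item $T$ contains a closed tight walk of length $1 \bmod k$;
\item $T$ has a perfect fractional matching on $V(H)$.
\end{enumerate}
\end{theo}

The proof rests on an isoperimetric result (Theorem~\ref{cuts}). If we delete a set of measure less than $b_\ell$ from an $\ell$-dimensional product space and split the rest into two non-adjacent sides, then one side is strictly heavier. Moreover, the heavier side cannot change under a small modification of the cut. Connectivity, aperiodicity and the fractional matching all follow from this fact. We use neither the Erd\H{o}s Matching Conjecture nor Feige's inequality.

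The same result applies to the connected version of the Erd\H{o}s matching problem, in which the matching must lie in one tight component.

\begin{theo}\label{connected}
Fix $k\ge2$. Among $n$-vertex $k$-graphs in which every tight component $T$ has $\nu(T)\le n/(k+1)$, the maximum number of edges is $(1-b_k+o(1))\binom nk$.
\end{theo}

\noindent For $k=4$ this is the endpoint $n=5s$ of the range in \cite{FLMW}. There the extremal density is $369/625$, and it rises to $409/625$ in the connected problem.

Section~\ref{sec:cuts} proves the isoperimetric theorem, using two facts on binomial distributions that are verified in Appendix~\ref{sec:app}. Section~\ref{sec:structure} derives Theorem~\ref{structure} from it. Theorems~\ref{main} and~\ref{connected} are proved in Sections~\ref{sec:main} and~\ref{sec:connected}.

\section{An isoperimetric theorem}\label{sec:cuts}

\noindent Fix an integer $\ell\ge1$. A \emph{product space} is a set $\Omega=\Omega_1\times\dots\times\Omega_r$, with $0\le r\le\ell$ finite factors, together with a product probability measure $\mu=\mu_1\times\dots\times\mu_r$. Points of mass zero are allowed. Two points are \emph{adjacent} if they differ in exactly one coordinate.

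\begin{defi}
A \textbf{cut} is a function $f:\Omega\to\{-1,0,1\}$ such that $|f(x)-f(y)|\le1$ for all adjacent $x,y$. Put $z(f)=\mu(f=0)$ and $m(f)=\E f$. The cut is \textbf{thin} if $z(f)<b_\ell$, and \textbf{positive} if $m(f)>0$.
\end{defi}

\begin{theo}\label{cuts}
Let $f$ and $g$ be thin cuts on a product space.
\begin{enumerate}[(a)]
\item We have $m(f)\ne0$.
\item If $|f-g|\le1$ everywhere, then $m(f)$ and $m(g)$ have the same sign.
\end{enumerate}
\end{theo}

Part (a) is a vertex-isoperimetric inequality of the kind that Harper \cite{H99} proved for Hamming graphs over large alphabets by compression and a variational argument. We claim no novelty for it, but our proof of (b) gives it as well. We will often use the following consequence of (a).
\begin{quote}
\emph{Continuity principle.} If the measures $\mu_i$ vary continuously and $f$ stays thin, then the sign of $m(f)$ does not change.
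\end{quote}

\subsection{Preliminary results}

\noindent The next two lemmas are proved in Appendix~\ref{sec:app}. The second is a relative of Simmons' inequality for binomial tails.

\begin{lem}\label{bvalue}
We have $1=b_0\ge b_1\ge b_2\ge\cdots$. For $\ell\ge1$, the minimum defining $b_\ell$ is attained at $t=j/(\ell+1)$ with $j=\lceil\ell/2\rceil$. For this $t$, both $j-1$ and $j$ are modes of $\Bin(\ell,t)$, and \eqref{bformula} holds.
\end{lem}

\begin{lem}\label{mode}
If $M$ is a mode of $Y\sim\Bin(r,t)$, then $\PP[Y\ge M]>\PP[Y\le M-2]$ and $\PP[Y\le M]>\PP[Y\ge M+2]$.
\end{lem}

We also use the reduction to two-point distributions, familiar from the work of Samuels \cite{S66}.

\begin{prop}\label{twopoint}
Let $\varphi,\psi$ be real functions on a finite probability space. There is a probability measure supported on at most two points under which $\varphi$ has the same mean and $\psi$ has no larger mean.
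\end{prop}

\begin{proof}
The measures with the given mean of $\varphi$ form a polytope cut out of the nonnegative orthant by two equations. The mean of $\psi$ is minimized at a vertex, and a vertex has at most two nonzero entries.
\end{proof}

\begin{defi}
A \textbf{system} is a product space with linearly ordered factors, together with a pair $F=(f,g)$ of cuts that are nondecreasing in every coordinate and satisfy $|f-g|\le1$. Its \textbf{law} is the pair consisting of the distribution of $f$ and the distribution of $g$. The system is \textbf{binomial} if $\Omega=\{0,1\}^r$, all $\mu_i$ are equal, and $F$ depends only on the number of ones.
\end{defi}

\begin{lem}\label{monotone}
Any two cuts $f,g$ on a product space with $|f-g|\le1$ have the same distributions as the two cuts of some system.
\end{lem}

\begin{proof}
We treat the coordinates in turn. For $h\in\{f,g\}$ and each value $y$ of the coordinates other than $i$, let $h^*(\cdot,y)$ be the nondecreasing quantile function on $(0,1]$ of $h(\cdot,y)$ under $\mu_i$. These finitely many step functions are constant on the intervals of a finite partition of $(0,1]$. Take these intervals, with their order and lengths, as the new $i$th factor.

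The function $h^*(\cdot,y)$ has the same distribution as $h(\cdot,y)$ and takes no new values. So the law and the cut condition in direction $i$ are preserved. An inequality $h(\cdot,y)\le h'(\cdot,y')+c$ passes to the quantile functions. With $c=1$, this preserves the cut condition in the other directions and the bound $|f-g|\le1$. With $c=0$, it preserves monotonicity in the coordinates already treated.
\end{proof}

\subsection{Proof of Theorem~\ref{cuts}}

\noindent A \emph{statistic} of a system is a quantity of the form $\E\varphi(f)+\E\psi(g)$, where $\varphi,\psi$ are fixed real functions on $\{-1,0,1\}$. Given statistics $\Phi$ and $\Psi$, a \emph{descent} is a continuous change of the measures $\mu_i$, with $\Omega$ and $F$ fixed, along which $\Phi$ is constant and $\Psi$ is nonincreasing.

The key step is the following symmetrization lemma. Its exchange argument is in the spirit of Zykov symmetrization, and its last step follows an idea of Hoeffding \cite{H56}.

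\begin{lem}\label{symm}
Let $\Phi,\Psi$ be statistics, and let $\cS$ be the class of all systems whose law lies in a given closed set. Suppose that $\cS$ is nonempty and that every descent starting in $\cS$ ends in $\cS$. Then $\cS$ contains a binomial system.
\end{lem}

\begin{proof}
Both statistics are affine in each $\mu_i$. By Proposition~\ref{twopoint}, a descent along a line segment reduces the support of $\mu_i$ to at most two points. Do this for each $i$, and discard points of mass zero and factors with one point. This replaces any member of $\cS$ by a member on a cube $\{0,1\}^r$, with no larger value of $\Psi$.

There are finitely many choices of $r$ and $F$ on cubes, and the vector of probabilities $p_i=\mu_i(1)$ ranges over a compact set. So $\Psi$ attains its minimum over $\cS$ on a cube. Among the minimizers on cubes, choose one with
\begin{enumerate}[(i)]
\item $r$ as small as possible, and, subject to this,
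\item the unweighted sum $\sum_{x\in\{0,1\}^r}(f(x)+g(x))$ as large as possible.
\end{enumerate}
We show that this system is binomial. We may assume $r\ge2$, since otherwise there is nothing to prove.

By (i), every $p_i$ lies in $(0,1)$. Also $\partial\Phi/\partial p_i\ne0$, since otherwise a descent would move $p_i$ to $0$ or $1$. No descent strictly decreases $\Psi$. Hence the Lagrange multiplier rule gives a real $\theta$ such that the statistic $\Gamma=\Psi-\theta\Phi$ satisfies
\begin{equation}\label{lagrange}
\frac{\partial\Gamma}{\partial p_i}=0\qquad\text{for all } i.
\end{equation}
Let $\Gamma_0$ be the value of $\Gamma$ on our system. Below, inequalities, maxima and minima of pairs of functions are taken pointwise in both entries. A statistic of a pair defined on a subcube is computed with the product of the remaining $\mu_j$.

\begin{cla}\label{third}
Fix $i$, and let $F^0,F^1$ be the restrictions of $F$ to $x_i=0$ and $x_i=1$. Let $G$ be a system on the other $r-1$ coordinates such that $F^0\le G\le F^0+1$ and either $G\le F^1$ or $G\ge F^1$. Then $\Gamma(G)\ge\Gamma_0$. The inequality is strict if $G\ge F^1$ and $G\ne F^1$.
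\end{cla}

\begin{proof}[Proof of Claim~\ref{third}]
Add a third point of mass zero to the $i$th factor, and let the restriction of $F$ to this point be $G$. The three restrictions form a chain and lie between $F^0$ and $F^0+1$. So, with the appropriate order on the three points, we again have a system in $\cS$.

Since $\Phi(F^0)\ne\Phi(F^1)$ and $0<p_i<1$, the measures on the three points that preserve $\Phi$ form a nondegenerate segment. One end is the present measure. At the other end the new point has positive mass, and at least one old point has mass zero. By \eqref{lagrange}, $\Gamma(F^0)=\Gamma(F^1)=\Gamma_0$. Therefore, when the new point has mass $q$, the value of $\Psi$ has changed by $q(\Gamma(G)-\Gamma_0)$. Minimality of $\Psi$ gives $\Gamma(G)\ge\Gamma_0$.

If equality holds, then the other end of the segment is also a minimizer. Suppose in addition that $G\ge F^1$ and $G\ne F^1$. At that end the restrictions of positive mass are $G$ alone, or $(F^0,G)$, or $(F^1,G)$. The first case contradicts (i), and the other two contradict (ii).
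\end{proof}

\begin{cla}\label{swap}
The pair $F$ is invariant under permutations of the coordinates.
\end{cla}

\begin{proof}[Proof of Claim~\ref{swap}]
Fix $i\ne j$, and let $F^{ab}$ be the restriction of $F$ to $(x_i,x_j)=(a,b)$. Put
\[
U=\max\{F^{10},F^{01}\}\qquad\text{and}\qquad W=\min\{F^{10},F^{01}\}.
\]
Both are systems on the other $r-2$ coordinates, and
\[
F^{00}\le W\le U\le F^{00}+1,\qquad F^{11}-1\le W\le U\le F^{11}.
\]
Apply Claim~\ref{third} in direction $i$ to the system $G$ that equals $U$ on $x_j=0$ and $F^{11}$ on $x_j=1$. The displayed inequalities show that $G$ satisfies its hypotheses. Since $\Gamma(G)-\Gamma_0=(1-p_j)(\Gamma(U)-\Gamma(F^{10}))$, we get
\[
\Gamma(U)\ge\Gamma(F^{10}),\quad\text{with equality only if } U=F^{10}.
\]
Next apply the claim in direction $j$ to the system that equals $W$ on $x_i=0$ and $F^{11}$ on $x_i=1$. This gives $\Gamma(W)\ge\Gamma(F^{01})$.

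For any function $\varphi$ and numbers $u,v$ we have $\varphi(\max\{u,v\})+\varphi(\min\{u,v\})=\varphi(u)+\varphi(v)$. Hence $\Gamma(U)+\Gamma(W)=\Gamma(F^{10})+\Gamma(F^{01})$, and both inequalities above are equalities. So $U=F^{10}$, that is, $F^{01}\le F^{10}$. Exchanging the roles of $i$ and $j$ gives $F^{01}=F^{10}$.
\end{proof}

It remains to show that all $p_i$ are equal. Suppose that $p_i\ne p_j$, and keep the other probabilities fixed. By Claim~\ref{swap}, every statistic has the form $\alpha+\beta(p_i+p_j)+\kappa p_ip_j$. For $\Gamma$, equation \eqref{lagrange} reads $\beta+\kappa p_j=\beta+\kappa p_i=0$, so $\beta=\kappa=0$. Thus $\Gamma$ is constant on the square $[0,1]^2$.

Both partial derivatives of $\Phi$ are nonzero at $(p_i,p_j)$, so the level curve of $\Phi$ through this point is a line or a branch of a hyperbola. Following it to the boundary of the square is a descent. It ends with $p_i$ or $p_j$ in $\{0,1\}$, contrary to (i).
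\end{proof}

\begin{proof}[Proof of Theorem~\ref{cuts}]
First let $h$ be a thin cut belonging to a binomial system. View $h$ as a function of the number of ones $Y\sim\Bin(r,t)$, and let $M$ be a mode of $Y$. Since $\PP[Y=M]\ge b_r\ge b_\ell$, we have $h(M)\ne0$. If $h(M)=1$, then $h=1$ on all levels from $M$ upwards, and $h\ge0$ on level $M-1$. Lemma~\ref{mode} gives
\[
m(h)\ge\PP[Y\ge M]-\PP[Y\le M-2]>0.
\]
The case $h(M)=-1$ is symmetric. Thus
\begin{equation}\label{signmode}
m(h)\,h(M)>0.
\end{equation}

Suppose that (a) fails. By Lemma~\ref{monotone}, there is $c<b_\ell$ such that the class of systems with $m(f)=0$ and $z(f)\le c$ is nonempty. It is preserved by descents for $\Phi=m(f)$ and $\Psi=z(f)$. By Lemma~\ref{symm} it contains a binomial system, which contradicts \eqref{signmode}.

Suppose that (b) fails. By Lemma~\ref{monotone}, there is $c<b_\ell$ such that the class of systems with
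\[
z(f)\le c,\qquad z(g)\le c,\qquad m(f)\le0\le m(g)
\]
is nonempty. Take $\Phi=z(f)$ and $\Psi=z(g)$. Both cuts stay thin along a descent, so the continuity principle shows that descents preserve this class. By Lemma~\ref{symm} it contains a binomial system. Now \eqref{signmode} gives $f(M)=-1$ and $g(M)=1$, which contradicts $|f-g|\le1$.
\end{proof}

\section{Proof of Theorem~\ref{structure} (Structure)}\label{sec:structure}

\noindent We begin with two consequences of Theorem~\ref{cuts}. The first produces a positive cut whose positive side is connected.

\begin{lem}\label{giant}
Let $Z$ be a subset of a product space $\Omega$ with $\mu(Z)<b_\ell$. Then $\Omega\setminus Z$ has a connected component $C$, with respect to adjacency, such that the cut $f_C$ equal to $1$ on $C$, to $0$ on $Z$ and to $-1$ elsewhere is positive.
\end{lem}

\begin{proof}
The quantity $\mu(Z)$ is affine in each $\mu_i$. So we can move $\mu_1,\mu_2,\dots$ in turn along line segments to point masses without ever increasing $\mu(Z)$. At the end $\mu$ is concentrated on one point $x$, and $x\notin Z$ because $\mu(Z)<1$. Let $C$ be the component of $x$. The cut $f_C$ is thin throughout and has $m(f_C)=1$ at the end. By the continuity principle it was positive at the start.
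\end{proof}

The second consequence replaces the extremal result on matchings that is used in \cite{AFHRRS,FLMW}. Its proof uses a weighted form of Sperner's double counting between consecutive levels of a cube.

\begin{lem}\label{light}
Let $f$ be a positive thin cut on $\Omega_1\times\dots\times\Omega_\ell$. Let $w_i:\Omega_i\to[0,\infty)$ satisfy $\E w_i\le1$ for each $i$. Then there is a point $x$ with $f(x)=1$ and $\sum_{i=1}^{\ell}w_i(x_i)<\ell+1$.
\end{lem}

\begin{proof}
Suppose not. Using Proposition~\ref{twopoint}, move each $\mu_i$ in turn along a line segment to a measure supported on at most two points, keeping $\E w_i$ fixed and not increasing $z(f)$. By the continuity principle, $f$ stays positive. Every point $x$ with $f(x)=1$ satisfies
\begin{equation}\label{excess}
\sum_i\bigl(w_i(x_i)-\E w_i\bigr)\ge1.
\end{equation}
Discard points of mass zero and factors with one point; such factors contribute nothing to \eqref{excess}. We are left with a cube $\{0,1\}^r$, whose points we regard as subsets of $\{1,\dots,r\}$. Label the factors so that $w_i(0)\le w_i(1)$, and put
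\[
p_i=\mu_i(1)\in(0,1),\qquad \gamma_i=p_i\bigl(w_i(1)-w_i(0)\bigr),\qquad \gamma^*(x)=\sum_{i\notin x}\gamma_i.
\]
Since $w_i(0)+\gamma_i=\E w_i\le1$, we have $0\le\gamma_i\le1$. The $i$th term of \eqref{excess} equals $\gamma_i(1-p_i)/p_i$ if $i\in x$, and $-\gamma_i$ otherwise. Multiplying by $\mu(x)$ turns \eqref{excess} into
\begin{equation}\label{local}
\sum_{i\in x}\gamma_i\,\mu(x\setminus\{i\})\ge\bigl(1+\gamma^*(x)\bigr)\mu(x).
\end{equation}

Among all positive thin cuts on this cube for which every point of $A=\{f=1\}$ satisfies \eqref{local}, choose $f$ with $|A|$ minimum. As $f$ is positive, $A$ is nonempty. Let $j$ be the least size of a member of $A$; by \eqref{local}, $j\ge1$. Let $A_j$ consist of the members of $A$ of size $j$, and let $D$ be the family of all their $(j-1)$-subsets. The members of $D$ are adjacent to $A$ and lie outside $A$, so $f=0$ on $D$.

For $i\notin y$ we have $1+\gamma^*(y\cup\{i\})=1+\gamma^*(y)-\gamma_i\ge\gamma^*(y)$. Hence \eqref{local} gives
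\[
\mu(A_j)\le\sum_{x\in A_j}\sum_{i\in x}\frac{\gamma_i\,\mu(x\setminus\{i\})}{1+\gamma^*(x)}
\le\sum_{y\in D}\mu(y)\sum_{i\notin y}\frac{\gamma_i}{1+\gamma^*(y)-\gamma_i}\le\mu(D),
\]
where the last inner sum is zero if $\gamma^*(y)=0$.

Define $g=f-1$ on $A_j\cup D$ and $g=f$ elsewhere. The points with $g=1$ lie in $A$ and have size at least $j+1$. So they are adjacent neither to $\{f=-1\}$ nor to $D$, and $g$ is a cut. Moreover,
\[
z(g)=z(f)+\mu(A_j)-\mu(D)\le z(f)\qquad\text{and}\qquad|f-g|\le1.
\]
By Theorem~\ref{cuts}(b), $g$ is a positive thin cut. Since $\{g=1\}=A\setminus A_j$, this contradicts the choice of $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
Put $\ell=k-d$ and $V=V(H)$. Let $\cO\subseteq V^k$ be the set of all orderings of edges of $H$. We consider its connected components, where two tuples are adjacent if they differ in one coordinate.

Let $\Sigma$ be the set of $d$-tuples of distinct vertices. For $\sigma\in\Sigma$ and a component $K$ of $\cO$, define a cut on $V^\ell$, with the uniform measure, by
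\[
f_{\sigma,K}(y)=\begin{cases}1&\text{if }(\sigma,y)\in K,\\ 0&\text{if }(\sigma,y)\notin\cO,\\ -1&\text{otherwise.}\end{cases}
\]
For large $n$, the degree condition gives $z(f_{\sigma,K})\le b_\ell-\eps/2$.

\begin{cla}\label{common}
There is a component $K$ such that $m(f_{\sigma,K})\ge\eps/4$ for all $\sigma\in\Sigma$.
\end{cla}

\begin{proof}[Proof of Claim~\ref{common}]
Fix $\sigma_0\in\Sigma$ and apply Lemma~\ref{giant} to $Z=\{y:(\sigma_0,y)\notin\cO\}$. For the resulting set $C$, all tuples $(\sigma_0,y)$ with $y\in C$ lie in one component $K$. Then $f_{\sigma_0,K}\ge f_C$, so $f_{\sigma_0,K}$ is positive.

If $\sigma,\sigma'\in\Sigma$ differ in one coordinate, then $(\sigma,y)$ and $(\sigma',y)$ are adjacent for every $y$. Hence $|f_{\sigma,K}-f_{\sigma',K}|\le1$. Any two members of $\Sigma$ are joined by a sequence of such changes. By Theorem~\ref{cuts}(b), $f_{\sigma,K}$ is positive for every $\sigma$.

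Now change the value of $f_{\sigma,K}$ from $1$ to $0$ at $\lceil\eps n^\ell/4\rceil$ points, or at all points with value $1$ if there are fewer. The result is a thin cut within distance $1$ of $f_{\sigma,K}$, so it is positive. In particular it still takes the value $1$, so the full number of points was changed. Therefore $m(f_{\sigma,K})\ge\eps/4$.
\end{proof}

Summing over $\sigma$, we obtain for large $n$ that
\begin{equation}\label{majority}
|K|-|\cO\setminus K|=n^\ell\sum_{\sigma\in\Sigma}m(f_{\sigma,K})\ge\frac{\eps}{5}n^k.
\end{equation}
Thus $K$ is the only component containing more than half of $\cO$. Permuting the $k$ coordinates maps components to components of the same size, so it fixes $K$. Hence $K$ is the set of all orderings of the edges in some $T\subseteq H$. Two edges share $k-1$ vertices exactly when they have adjacent orderings, so $T$ is a tight component. Dividing \eqref{majority} by $2\cdot k!$ gives (1).

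For (2), take $x^0=(v_1,\dots,v_k)\in K$. The tuple $(v_k,v_1,\dots,v_{k-1})$ also lies in $K$, so $K$ contains a path $x^0,x^1,\dots,x^t$ ending at it. Write these tuples one after another and append $v_k$. Since consecutive tuples differ in one coordinate, any $k$ consecutive terms form the vertex set of some $x^i$. The sequence has $(t+1)k+1$ terms, and it begins and ends with $v_1,\dots,v_k$. Identifying these two ends gives a closed tight walk in $T$ of length $tk+1$.

For (3), we pass to the link of the lightest vertices, as in \cite{AFHRRS}. Suppose that $T$ has no perfect fractional matching. By linear programming duality there is $\omega:V\to[0,\infty)$ with $\sum_v\omega(v)<n/k$ and $\sum_{v\in e}\omega(v)\ge1$ for all $e\in T$. Let $\sigma$ list $d$ vertices of smallest weight, and let $c$ be their average weight. Then $c<1/k$. Put $w=0$ on $\sigma$, and
\[
w(v)=\frac{\omega(v)-c}{1/k-c}\ge0\qquad\text{for the other vertices }v.
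\]
The values $\omega(v)-c$ sum to zero over $\sigma$, so $\sum_vw(v)<n$. If $f_{\sigma,K}(y)=1$, then $y$ avoids $\sigma$ and
\[
\sum_{i=1}^{\ell}w(y_i)\ge\frac{1-dc-\ell c}{1/k-c}=k\ge\ell+1.
\]
This contradicts Lemma~\ref{light}.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:main}

\noindent Put $\ell=k-d$. For completeness, we first recall the lower bound of Han and Zhao \cite{HZ16}. Let $t=\lceil\ell/2\rceil/(\ell+1)$, $|X|=\lfloor tn\rfloor$ and $a=\lfloor kt\rfloor$. By Lemma~\ref{bvalue}, every $d$-set lies in at most $(b_\ell+o(1))\binom{n-d}{\ell}$ non-edges of $H(X,a)$. The edges of a tight Hamilton cycle would all satisfy $|e\cap X|\ge a+1$, or all satisfy $|e\cap X|\le a-1$. But the average of $|e\cap X|$ over these edges is $k|X|/n$, which lies strictly between $a-1$ and $a+1$ for large $n$. Hence $h_d(k)\ge1-b_\ell$.

For the upper bound we use the following notion and theorem of Lang and Sanhueza-Matamala. They refine the framework introduced in \cite{LS22}.

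\begin{defi}[\cite{LS24}]
Let $\cP$ be a family of $s$-vertex $k$-graphs. A \textbf{Hamilton framework} for $\cP$ assigns to each $H\in\cP$ a spanning subgraph $T(H)$ such that
\begin{enumerate}[(F1)]
\item $T(H)$ is a tight component of $H$;
\item $T(H)$ has a perfect fractional matching;
\item $T(H)$ contains a closed tight walk of length $1\bmod k$;
\item $T(H)\cup T(H')$ is tightly connected whenever $H,H'\in\cP$ are obtained by deleting distinct vertices from the same $(s+1)$-vertex $k$-graph.
\end{enumerate}
\end{defi}

\begin{theo}[Lang and Sanhueza-Matamala \cite{LS24}]\label{framework}
Let $k\ge2$ and $s\ge2k$, and let $n$ be sufficiently large in terms of $k$ and $s$. Let $\cP$ be a family of $s$-vertex $k$-graphs that has a Hamilton framework. Let $G$ be an $n$-vertex $k$-graph in which every set of $2k$ vertices lies in at least $(1-1/s^2)\binom{n-2k}{s-2k}$ sets $S$ of size $s$ with $G[S]\in\cP$. Then $G$ has a tight Hamilton cycle.
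\end{theo}

Fix $\eps>0$. Let $s$ be large in terms of $k$ and $\eps$, and let $n$ be large in terms of $s$. Let $\cP$ be the family of all $s$-vertex $k$-graphs $H$ with $\delta_d(H)\ge(1-b_\ell+\eps)\binom{s-d}{\ell}$.

\begin{cla}\label{hasframework}
The family $\cP$ has a Hamilton framework.
\end{cla}

\begin{proof}[Proof of Claim~\ref{hasframework}]
Let $T(H)$ be the component given by Theorem~\ref{structure}. It is spanning and satisfies (F1)--(F3). Let $H,H'$ be as in (F4), and let $H_0$ be the $k$-graph induced on their $s-1$ common vertices. At most $\frac ks\binom sk$ edges of $H$ lie outside $H_0$. For $s>10k/\eps$, part (1) of Theorem~\ref{structure} therefore shows that $T(H)$ contains more than half of the edges of $H_0$. The same holds for $T(H')$. So the two components share an edge, and (F4) follows.
\end{proof}

Now let $G$ be an $n$-vertex $k$-graph with $\delta_d(G)\ge(1-b_\ell+2\eps)\binom{n-d}{\ell}$. Fix distinct vertices $v_1,\dots,v_{2k}$, and choose $v_{2k+1},\dots,v_s$ independently and uniformly at random. With probability at least $1-s^2/n$, all $s$ vertices are distinct. Conditioned on this, they form a uniformly random $s$-set $S$ containing $v_1,\dots,v_{2k}$.

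For a $d$-set $I\subseteq\{1,\dots,s\}$, let $N_I$ count the $\ell$-sets $J\subseteq\{2k+1,\dots,s\}\setminus I$ for which $\{v_i:i\in I\cup J\}$ is an edge of $G$. Condition on any distinct values of the $v_i$ with $i\in I$. Since $s$ and $n$ are large, $N_I$ has mean at least $(1-b_\ell+3\eps/2)\binom{s-d}{\ell}$. Changing one of the remaining vertices changes $N_I$ by at most $s^{\ell-1}$. By the bounded differences inequality \cite{M89},
\[
\PP\Bigl[N_I<(1-b_\ell+\eps)\tbinom{s-d}{\ell}\Bigr]\le e^{-cs}
\]
for some $c=c(k,\eps)>0$. A union bound over $I$ shows that $G[S]\notin\cP$ for at most a fraction $s^de^{-cs}/(1-s^2/n)\le1/s^2$ of the sets $S$.

By Claim~\ref{hasframework} and Theorem~\ref{framework}, $G$ has a tight Hamilton cycle. As $\eps$ was arbitrary, $h_d(k)\le1-b_\ell$. \qed

\section{Proof of Theorem~\ref{connected}}\label{sec:connected}

\noindent For the lower bound, let $j=\lceil k/2\rceil$ and $|X|=\lfloor jn/(k+1)\rfloor$. By Lemma~\ref{bvalue}, $H(X,j-1)$ has $(1-b_k+o(1))\binom nk$ edges. In any tight component $T$, either every edge has at least $j$ vertices in $X$, or every edge has at least $k+2-j$ vertices outside $X$. Hence, for $n\ge k+1$,
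\[
\nu(T)\le\max\Bigl\{\frac{|X|}{j},\frac{n-|X|}{k+2-j}\Bigr\}\le\frac n{k+1}.
\]

For the upper bound we need the fractional form of the Frankl--R\"odl--Pippenger theorem.

\begin{lem}[Kahn \cite{K96}]\label{kahn}
For all $k\ge2$ and $\eta>0$ there is $\delta>0$ with the following property. Suppose that a $k$-graph $T$ has a fractional matching of total weight $\tau$ in which the edges through any two given vertices have total weight at most $\delta$. Then $\nu(T)\ge(1-\eta)\tau$.
\end{lem}

Fix $\eps>0$, let $n$ be large, and let $H$ be a $k$-graph on an $n$-set $V$ with $e(H)\ge(1-b_k+\eps)\binom nk$. We apply Sections~\ref{sec:cuts} and~\ref{sec:structure} with $\ell=k$. The set $Z$ of tuples in $V^k$ that are not orderings of edges has uniform measure at most $b_k-\eps/2$. Let $C$ and $f_C$ be given by Lemma~\ref{giant}. The edges underlying $C$ lie in one tight component $T$.

Let $\tau\le n$ be the largest total weight of a fractional matching of $T$ in which each edge has weight at most $n^{3/2-k}$. By duality, there are nonnegative functions $\omega$ on $V$ and $u$ on $T$ such that
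\[
\sum_v\omega(v)+n^{3/2-k}\sum_eu(e)=\tau\qquad\text{and}\qquad u(e)+\sum_{v\in e}\omega(v)\ge1\quad\text{for all }e\in T.
\]
Put $\eta=\eps/(4k)$. Call an edge of $T$ \emph{light} if its $\omega$-weight is less than $1-\eta/2$. A light edge has $u(e)>\eta/2$, so there are at most $2n^{k-1/2}/\eta$ light edges. Obtain $g$ from $f_C$ by giving the value $0$ to all their orderings. Then $z(g)\le b_k-\eps/3$, and $g$ is positive by Theorem~\ref{cuts}(b).

Add a new point $*$ to each factor, and put $g=0$ on all tuples containing $*$. Raise the mass of $*$ continuously from $0$ to $\eta$ in each factor, keeping the measure uniform on $V$. This increases $z(g)$ by at most $k\eta=\eps/4$, so $g$ stays thin and positive. Define
\[
w(*)=0\qquad\text{and}\qquad w(v)=\frac{(k+1)\,\omega(v)}{1-\eta/2}\quad\text{for }v\in V.
\]
Every point with $g=1$ has $w$-weight at least $k+1$. So Lemma~\ref{light} forces $\E w>1$, which gives
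\[
\tau\ge\sum_v\omega(v)>\frac{1-\eta/2}{1-\eta}\cdot\frac{n}{k+1}\ge\Bigl(1+\frac\eta2\Bigr)\frac n{k+1}.
\]
In our fractional matching, the edges through any two vertices have total weight at most $n^{-1/2}$. Lemma~\ref{kahn} now yields $\nu(T)\ge(1-o(1))\tau>n/(k+1)$. \qed

\appendix
\section{Appendix}\label{sec:app}

\noindent Comparing consecutive probabilities shows that $i$ is a mode of $\Bin(r,t)$ exactly when $i/(r+1)\le t\le(i+1)/(r+1)$.

\subsection{Proof of Lemma~\ref{bvalue}}

\begin{proof}
Adding an independent variable does not increase the largest point probability, so $b_{\ell+1}\le b_\ell$.

The function $t\mapsto\PP[\Bin(\ell,t)=i]$ is log-concave. On the interval where $i$ is a mode, it is therefore smallest at an endpoint. Hence $b_\ell=\min_{0\le j\le\ell+1}\beta_j$, where
\[
\beta_j=\binom{\ell+1}{j}\frac{j^j(\ell+1-j)^{\ell+1-j}}{(\ell+1)^{\ell+1}}
\]
is the largest point probability at $t=j/(\ell+1)$, and $0^0=1$. Put $a_j=(1+1/j)^j$ for $j\ge1$ and $a_0=1$. This sequence is increasing, and $\beta_{j+1}/\beta_j=a_j/a_{\ell-j}$. So $\beta_j$ is smallest at $j=\lceil\ell/2\rceil$. This gives the exact expression in \eqref{bformula}, and Stirling's formula gives the asymptotic one.
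\end{proof}

\subsection{Proof of Lemma~\ref{mode}}

\begin{proof}
Replacing $Y$ by $r-Y$ exchanges the two inequalities, so we prove the first. It is clear for $M\le1$, so let $M\ge2$. We have $t\ge M/(r+1)$, and $\PP[Y\ge M]-\PP[Y\le M-2]$ is nondecreasing in $t$. So we may take $t=M/(r+1)$.

Put $v=r+1-M$, and for $s\ge0$ let $R_s=\PP[Y=M+s]$ and $L_s=\PP[Y=M-2-s]$. We must show that $\sum_s(R_s-L_s)>0$. We have $R_0>L_0$. Whenever $R_{s-1}$ and $L_{s-1}$ are positive,
\[
\frac{R_s}{R_{s-1}}=\frac{1-s/v}{1+s/M}\qquad\text{and}\qquad\frac{L_s}{L_{s-1}}=\frac{1-(s+1)/M}{1+(s+1)/v}.
\]
Clearing denominators shows that the first ratio is smaller than the second exactly when
\begin{equation}\label{crossing}
s(s+1)\Bigl(\frac1v-\frac1M\Bigr)>1.
\end{equation}

If $R_s\ge L_s$ for all $s$, we are done. Otherwise let $s_0\ge1$ be the first index with $R_{s_0}<L_{s_0}$. Then $R_{s_0-1}\ge L_{s_0-1}>0$, so \eqref{crossing} holds at $s_0$, and hence for all larger $s$. By induction, $R_s\le L_s$ for all $s\ge s_0$.

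Finally, $\E Y=M-t$ gives
\[
\sum_s(s+t)R_s=(1-t)\PP[Y=M-1]+\sum_s(s+2-t)L_s>\sum_s(s+t)L_s.
\]
Since $R_s-L_s$ is nonnegative before $s_0$ and nonpositive from $s_0$ on,
\[
(s_0+t)\sum_s(R_s-L_s)\ge\sum_s(s+t)(R_s-L_s)>0.\qedhere
\]
\end{proof}

\end{document}
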